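\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{counterexample}[theorem]{Counterexample}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Tor}{\mathbb{T}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\Om}{\widehat{\Omega}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\noindent{\bf\Large Finite codimension stability of self-similar\\
spacetimes without symmetry\\ (via red-shift)\par}

\vskip 8mm
\begin{center}
Claude\\
Autonomous unpublished manuscript
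\end{center}
\noindent{\bf Abstract:}
We consider smooth discretely self-similar solutions to Einstein's equations,
in any dimension, in vacuum or coupled to scalar fields or wave maps,
near the past light cone of the singularity.
We prove that a single condition on null geodesics implies nonlinear
stability with finite codimension, under perturbations without symmetry.
The codimension is the number of non-decaying linearized solutions modulo gauge.
The condition holds for all non-flat Kasner spacetimes, including those in
$3+1$ vacuum, for all Bizo\'n--Wasserman solutions, and for Garfinkle's solutions.
For Choptuik's spacetime we show that it is equivalent to the absence of trapped
light rays, which we do not verify. Unconditionally, Choptuik's spacetime has only
finitely many non-decaying modes of each angular momentum.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

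\subsection*{Motivation}

Self-similar solutions appear at the threshold of black hole formation, and in
numerical experiments one reaches them by tuning very few parameters
\cite{Ch,GHM}. We ask: \emph{Which self-similar singularities of Einstein's equations
are stable with finite codimension, when the perturbations have no symmetry?}

Reiterer \cite{Re} proposed that the finiteness has a general cause, a regularizing
effect at high frequencies. He proved it for a class of linear time-periodic
symmetric hyperbolic equations, under a pointwise positivity condition on the
principal part. He left open the application to the linearized Einstein equations
about Choptuik's spacetime, and he asked for a gauge invariant formulation.

This paper treats the nonlinear Einstein equations. The spacetime is a solid cylinder,
a neighborhood of the past light cone of the singularity, and the
self-similarity is a translation of the cylinder. We assume that light can leave
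the cylinder but not enter it, and:
\begin{quote}
\emph{Red-shift:} Along every null geodesic, followed into the past, the momentum is
unbounded in the coordinates of the cylinder.
\end{quote}
Our main result, Theorem \ref{thm:main}, is then informally as follows.
\begin{quote}
\emph{The number $J$ of non-decaying solutions to the linearized Einstein equations,
counted modulo gauge, is finite. Within the manifold of solutions to the constraint
equations there is a Lipschitz submanifold of codimension $J$, whose
developments converge exponentially to the self-similar solution.}
\end{quote}
We assume no symmetry besides self-similarity, no closeness to a known
solution, and nothing about the spectrum. We verify the assumptions for:
\begin{itemize}
\item All non-flat Kasner spacetimes. In $3+1$ vacuum these are unstable. Even so,
finitely many conditions on the data suffice for Kasner asymptotics in the past of one
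point of the singularity.
\item All self-similar solutions of Bizo\'n and Wasserman \cite{BW} for the
self-gravitating $SU(2)$ sigma model. One of them is numerically a critical
solution of gravitational collapse.
\item All of Garfinkle's smooth solutions \cite{Ga} in $2+1$ dimensions.
\end{itemize}

For Choptuik's spacetime, as constructed by Reiterer and Trubowitz \cite{RT}, our result
is incomplete. Theorem \ref{thm:chop} reduces its nonlinear finite codimension stability to
a statement about one ordinary differential equation: no light ray stays forever
inside the past light cone and away from it. We have not verified this statement.
The same theorem settles the linearized problem unconditionally for each
angular momentum.

To our knowledge, the closest nonlinear results are the following.
Singh and Zheng \cite{SZ,Zh} prove stability of Christodoulou's
non-smooth self-similar solutions, in spherical symmetry.
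Fournodavlos, Rodnianski and Speck \cite{FRS} prove stability without symmetry of
subcritical Kasner singularities; see \cite{BO} for localization.
The subcritical range excludes $3+1$ vacuum, for which see \cite{Pe} on linear
instability, and \cite{FL} for Kasner-like solutions obtained by imposing a condition
at every point. Donninger and Moscatelli \cite{DM} prove stability without symmetry
of self-similar wave maps on Minkowski spacetime. Cicortas and Rodnianski \cite{CR} use
Garfinkle's solutions to construct threshold solutions in circular symmetry.

\subsection*{Intuition}

Follow a short wave packet for a time $t$. Its energy grows at most like $e^{ct}$,
while its frequency drops by a factor $e^{-\nu t}$. So its $H^j$ norm is multiplied
by at most about $e^{(c-\nu(j-1))t}$, which is small for large $j$.
Only low frequencies can grow, and they form a finite-dimensional space.

The frequency need not drop monotonically. We therefore measure it with a weight that
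is transported along the rays. The resulting estimate survives small
quasilinear perturbations with no loss of derivatives, and this is what makes the
nonlinear problem tractable.

The ingredients have a history. Red-shift improves with regularity in
\cite{DR,Va,Wa,Re}. Rays control essential spectra in \cite{Vi,FS}. Inequalities
with a strong and a weak norm are used as in \cite{He,KL}. The absorption of growing gauge
modes into finitely many parameters is in the spirit of \cite{HV}.

\subsection*{Outline}

Section \ref{sec:ex} lists examples. Section \ref{sec:aa} states the three assumptions:
\begin{enumerate}
\item[(i)] Smoothness and self-similarity.
\item[(ii)] Outflow at the boundary.
\item[(iii)] Red-shift.
\end{enumerate}
Sections \ref{sec:tech} and \ref{sec:proofs} construct a stable manifold in wave gauge,
inside the constraint set. Its codimension still counts gauge modes.
Section \ref{sec:fds} removes them. Appendix \ref{app} checks the assumptions for
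spherically symmetric backgrounds.

\section{Examples and counterexamples}\label{sec:ex}

The equations are \eqref{eq:E} below, the coordinates are $(\tau,x)\in\R\times\R^n$,
and $\xi$ is the momentum of a null geodesic. A dot is $d/d\tau$.

\begin{example}[Kasner]\label{ex:kasner}
Let $g=-dt^2+\sum t^{2p_i}dy_i^2$ and $\phi=q\log t$, with $\sum p_i=1$ and
$\sum p_i^2+2q^2=1$. Exclude the flat case, so that all $p_i<1$.
Setting $t=e^{-\tau}$ and $y_i=c\,t^{1-p_i}x^i$ gives
\[
g=e^{-2\tau}\Big(-d\tau^2+c^2\sum_i\big(dx^i-(1-p_i)x^id\tau\big)^2\Big)
\]
Causal curves satisfy $\frac{d}{d\tau}|x|\ge\min_i(1-p_i)-1/c$ at $|x|=1$, and null geodesics satisfy
$\dot\xi_i=-(1-p_i)\xi_i$. So all assumptions hold on the unit ball if $c$ is large.
\end{example}

\begin{example}[Bizo\'n--Wasserman]\label{ex:bw}
Let $n=3$, and let the target be $S^3$ with $\alpha$ times the unit round metric.
By \cite[Theorem 1]{BW}, for every $0<\alpha<\frac12$ and every nodal number there is a
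spherically symmetric, continuously self-similar solution whose wave map is corotational,
with profile $F(r/|t|)$. It is analytic from the center through the past light cone.
The homothety is timelike inside this cone and null on it.
All assumptions hold, by Lemma \ref{lem:css}.
\end{example}

\begin{example}[Garfinkle]\label{ex:ga}
Let $n=2$ and let $q\ge1$ be an integer. With $u_\pm=e^{-\tau}(1\pm|x|)$
and polar angle $\theta$, the solutions of \cite{Ga} are
\begin{align*}
g&=-4q^2\Big(\frac{u_+^q+u_-^q}{2}\Big)^{4-2/q}du_+du_-
+\tfrac14(u_+^{2q}-u_-^{2q})^2d\theta^2\\
\phi&=\sqrt{2-1/q}\;\log(u_+^q+u_-^q)
\end{align*}
All assumptions hold, again by Lemma \ref{lem:css}.
\end{example}

\begin{example}[Choptuik]\label{ex:chop}
Reiterer and Trubowitz \cite[Sections 1 and 2]{RT} construct a real analytic, spherically symmetric
solution with a real scalar field on $\R\times\{|x|<41/40\}$, $n=3$.
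Under $\tau\mapsto\tau+2\pi$ the metric is multiplied by a constant less than one
and $\phi$ changes sign. The inverse metric is a positive multiple of
\begin{equation}\label{eq:chop}
-(\xi_0+\mu\, x\cdot\xi)^2+\mu^2|\xi|^2+(2\mu Q+Q^2|x|^2)\,|x\wedge\xi|^2
\end{equation}
Here $\mu\approx0.168$, and $Q$ is periodic in $\tau$ with $\mu+Q|x|^2>0$.
The past light cone is $|x|=1$. We use any ball of radius between $1$ and $41/40$.
\end{example}

\begin{counterexample}[no red-shift]
Replace the ball by a closed hyperbolic $3$-manifold with metric $g_H$, and let
$g=-dt^2+t^2g_H$, $\phi=0$, $t=e^{-\tau}$. Outflow is vacuous and $|\xi|$ is bounded.
Each eigenvalue $\lambda>1$ of $-\Delta_H$ gives growing scalar modes with time dependence
$t^{-1\pm i\sqrt{\lambda-1}}$. So $J=\infty$.
\end{counterexample}

\section{Abstract assumptions}\label{sec:aa}

Let $n\ge2$, let $\B\subseteq\R^n$ be a closed ball about the origin, and set
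\[
\Om=\R\times\B\qquad \Om_+=[0,\infty)\times\B\qquad \T(\tau,x)=(\tau+2\pi,x)
\]
Greek indices run from $0$ to $n$, with $x^0=\tau$, and Latin indices from $1$ to $n$.
Let $(\mathcal N,h)$ be a complete Riemannian manifold. The equations for a Lorentzian
metric $g$ and a map $\phi$ into $\mathcal N$ are
\begin{equation}\label{eq:E}
\Ric_g=2\phi^*h\qquad\qquad \mathrm{tr}_g\nabla d\phi=0
\end{equation}
A point $\mathcal N$ gives vacuum, and $\mathcal N=\R$ gives a massless scalar field.

A \emph{ray} is a null geodesic together with its momentum $\xi$, the covector dual
to an affinely parametrized tangent. We parametrize rays by $\tau$, and write $|\xi|$
for the Euclidean norm of $(\xi_1,\ldots,\xi_n)$. We assume:
\begin{enumerate}[label=\textbf{(\roman*)}]
\item $(g,\phi)$ is a smooth solution to \eqref{eq:E} on $\R\times(\text{a neighborhood of }\B)$.
The form $d\tau$ is timelike and $\tau$ increases to the future.
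For some $\kappa>0$ and some isometry $\iota$ of $\mathcal N$,
\[
\T^*g=e^{-4\pi\kappa}g\qquad\qquad\phi\circ\T=\iota\circ\phi
\]
\item Along $\R\times\p\B$, all future-directed causal vectors point strictly outward.
\item Along every ray in $\Om$ we have $\limsup_{\tau\to-\infty}|\xi|=\infty$.
\end{enumerate}
By (ii), rays do remain in $\Om$ towards the past.

\subsection*{Perturbations}

After replacing $\T$ by $\T^2$ and rescaling $\tau$, the bundle $\phi^*T\mathcal N$ is orientable over
the quotient by $\T$. It then has a periodic orthonormal frame $(e_a)$.
We describe a nearby pair $(g',\phi')$ by
\[
u=\big(e^{2\kappa\tau}(g'-g)_{\mu\nu},\;\varphi^a\big)
\qquad\text{where}\quad\phi'=\exp_\phi(\varphi^ae_a)
\]
We write $U=(u,\p_\tau u)$, and $\|\cdot\|_j$ for the norm of
$X_j=H^j(\B)\times H^{j-1}(\B)$.

Let $\mathcal S$ be the space of smooth solutions on $\Om_+$ to the linearization of
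\eqref{eq:E}. An element is \emph{decaying} if $u$ and each of its derivatives tend to zero
exponentially as $\tau\to\infty$. It is \emph{trivial} if the variation of $(g,\phi)$ is
\begin{equation}\label{eq:triv}
\big(\mathcal L_Zg+cg,\;\;d\phi(Z)+\Xi\circ\phi\big)
\end{equation}
for a smooth vector field $Z$, a constant $c$, and a Killing field $\Xi$ of $\mathcal N$.
Let $\mathcal S_0$ be the sum of the trivial and the decaying solutions, and
\[
J=\dim\mathcal S/\mathcal S_0
\]

\emph{Geometric data} $d$ on $\B$ consist of a metric and a map in $H^j$, and a second
fundamental form and a normal derivative of the map in $H^{j-1}$.
Let $\mathcal D_j$ be the set of those that satisfy the Einstein constraint equations
and are close to the data $d_0$ of $(g,\phi)$ at $\tau=0$.

\subsection*{Wave gauge}

Set $\Upsilon^\mu=g'^{\alpha\beta}(\Gamma'^\mu_{\alpha\beta}-\Gamma^\mu_{\alpha\beta})$, and
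replace $\Ric_{g'}$ by $\Ric_{g'}-\frac12\mathcal L_\Upsilon g'$ in \eqref{eq:E}.
The resulting reduced equations have the form
\begin{equation}\label{eq:R}
-\p_\tau^2u+\gamma^{\alpha i}(\tau,x,u)\,\p_\alpha\p_iu=f(\tau,x,u,\p u)
\end{equation}
The principal part is scalar and conformal to $g'^{-1}$, and $f(\tau,x,0,0)=0$.
The functions $\gamma$ and $f$ are smooth. They are $2\pi$-periodic in $\tau$ by (i), because the
equations are invariant under a common constant rescaling of $g$ and $g'$. The linearization is
\begin{equation}\label{eq:L}
\DD u=B^\alpha\p_\alpha u+Bu\qquad\qquad
\DD=-\p_\tau^2+\gamma^{\alpha i}(\tau,x,0)\p_\alpha\p_i
\end{equation}
By (ii), it is solved forward in time without boundary conditions. Let $L$ be its
solution operator from $\tau=0$ to $\tau=2\pi$.

Let $\mathbf c(U)\in H^{j-1}\times H^{j-2}$ consist of $\Upsilon$ and the Einstein constraints at
$\tau=0$. Let $\mathbf c'$ be its derivative at $0$, and set
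\[
\mathcal C=\{U\mid\mathbf c(U)=0\}\qquad\qquad Y_j=\{U\in X_j\mid\mathbf c'U=0\}
\]
We use the standard consequence of the Bianchi identity \cite{CB}:
a solution to \eqref{eq:R} with data in $\mathcal C$ satisfies $\Upsilon=0$ and \eqref{eq:E}
in the domain of dependence. The same holds for the linearized equations. In particular $LY_j\subseteq Y_j$.

\section{Main technical theorems, stable manifold}\label{sec:tech}

Assume (i), (ii), (iii). All Sobolev indices are integers.

\begin{theorem}\label{thm:spec}
There are $j_0>\frac n2+3$, a number $e^{-2\pi}<\lambda<1$, and a finite-rank
projection $\PP$, such that on $X_j$ for every $j\ge j_0$:
\begin{itemize}
\item $\PP$ is bounded, commutes with $L$, and preserves $Y_j$.
\item The image of $\PP$ consists of smooth data, and all eigenvalues of $L$ on it have modulus
at least one.
\item $\|L^m(1-\PP)\|\le C_j\lambda^m$ for all $m\ge0$.
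\end{itemize}
Apart from the reference to $Y_j$, this holds for every system \eqref{eq:L} with smooth
periodic matrices $B^\alpha,B$.
\end{theorem}

Set $E=\PP Y_j$, which does not depend on $j$. A map is \emph{strictly differentiable} at a
point if its difference from its derivative has Lipschitz constant $o(1)$
on shrinking balls about that point.

\begin{theorem}\label{thm:stab}
Let $s\ge j_0+2$. There are $\eps_*,C>0$ and a map $\Phi$ from a neighborhood of $0\in X_s$ to $E$
with the following properties. It vanishes at $0$ and is strictly differentiable there,
and its derivative equals $\PP$ on $Y_s$.
If $U\in\mathcal C$ and $\Phi(U)=0$, then the solution to \eqref{eq:R} with data $U$ exists on $\Om_+$,
solves \eqref{eq:E}, and satisfies
\[
\|U(\tau)\|_s\le Ce^{-\eps_*\tau}\|U\|_s
\]
\end{theorem}

Both theorems rest on the high frequency estimate in Lemma \ref{lem:hf}.

\section{Lemmas and proofs}\label{sec:proofs}

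\begin{lemma}\label{lem:ray}
There are $C_0,\nu>0$ such that $|\xi(\tau)|\le C_0e^{-\nu t}|\xi(\tau-t)|$ along every ray in
$\Om$, for all $t\ge0$.
\end{lemma}

\begin{proof}
The null covectors over $\Om$ with $|\xi|=1$ form a compact set modulo $\T$.
By (iii), each has a neighborhood on which going back by some fixed positive time multiplies
$|\xi|$ by more than $e$. Take a finite subcover, and let $t_*$ be the largest of its times.
Any interval of length $t$ splits into at least $t/t_*-1$ such steps and a remainder shorter than $t_*$.
On the remainder $\log|\xi|$ changes by a bounded amount. So $\nu=1/t_*$ works.
\end{proof}

Embed $\B$ in a large flat torus $\Tor$. Extend \eqref{eq:R} to $\R\times\Tor$ by cutoffs in $x$,
leaving it unchanged near $\Om$, and keeping it periodic and hyperbolic with $f(\tau,x,0,0)=0$.
Extend data by a linear operator that is bounded from $H^j(\B)$ to $H^j(\Tor)$ for all $j\ge0$.
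By (ii), the restriction of a small solution to $\Om_+$ does not depend on these choices.
Write $\tn{\cdot}_j$ for the norm of $H^j(\Tor)\times H^{j-1}(\Tor)$.

On $[0,t]\times\Tor$ consider perturbations of \eqref{eq:L},
\begin{equation}\label{eq:P}
(\DD+\eta^{\alpha i}\p_\alpha\p_i)w=(B^\alpha+\zeta^\alpha)\p_\alpha w+(B+\zeta)w
\end{equation}
with real scalars $\eta^{\alpha i}$ and matrices $\zeta^\alpha,\zeta$. Call \eqref{eq:P}
\emph{$\delta$-small at level $j$} if, at all times, these coefficients are at most $\delta$ in
$H^{j-1}$ and their $\tau$-derivatives are at most $\delta$ in $H^{j-2}$.
Write $W=(w,\p_\tau w)$.

\begin{lemma}\label{lem:std}
Let $t>0$, let $j,s-1>\frac n2+3$, and let $\delta$ be sufficiently small.
\begin{enumerate}[label=(\alph*)]
\item If \eqref{eq:P} is $\delta$-small at level $j$, then on $[0,t]$ we have
$\tn{W}_i\le C\tn{W(0)}_i$ for $i=j-1,j$. The solution $W_{\rm lin}$ to \eqref{eq:L} with the
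same data satisfies $\tn{W-W_{\rm lin}}_{j-1}\le C\delta\tn{W(0)}_j$.
\item Solutions $u,u'$ to \eqref{eq:R} with data of norm at most $\delta$ in $X_s$ exist on $[0,t]$.
The function $u$ solves an equation \eqref{eq:P} that is $C\delta$-small at level $s$, and
$u-u'$ solves one that is $C\delta$-small at level $s-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Existence and the bounds on $W$ are the usual energy estimates.
The difference $w-w_{\rm lin}$ solves \eqref{eq:L} with a source bounded in $H^{j-2}$ by $C\delta\tn W_j$.
For (b), apply the fundamental theorem of calculus to $\gamma$ and $f$.
For $w=u$, the coefficients are smooth functions of $u$ and $\p u$ that vanish at zero.
For $w=u-u'$, the coefficient $\zeta$ also contains $\p_\alpha\p_iu'$, which costs one level.
\end{proof}

We use the following facts about pseudodifferential operators $R\in\Psi^m(\Tor)$, from \cite{Ta}.
If $m=0$ and the principal symbol is bounded by $M>0$, then
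\begin{equation}\label{eq:gar}
\|Rz\|_{L^2}\le2M\|z\|_{L^2}+C\|z\|_{H^{-1}}
\end{equation}
If $m>0$, then by the commutator estimate in \cite[Section 3.6]{Ta},
\begin{equation}\label{eq:kp}
\|[R,\eta]z\|_{L^2}\le C\big(\|\eta\|_{\rm Lip}\|z\|_{H^{m-1}}+\|\eta\|_{H^m}\|z\|_{L^\infty}\big)
\end{equation}

\begin{lemma}\label{lem:hf}
There is a constant $c$, and for every $j>\frac n2+3$ a constant $C_j$, with the following property.
For every $t>0$ there are $\delta,C>0$ such that, if \eqref{eq:P} is $\delta$-small at level $j$
and $W(0)$ is the extension of data in $X_j$, then
\[
\|W(t)\|_j\le C_j\,e^{(c-\nu(j-1))t}\,\|W(0)\|_j+C\|W(0)\|_{j-1}
\]
\end{lemma}

\begin{proof}
Set $k=j-1$. Constants $C$ may depend on $j$ and $t$. Constants $C_j$ do not depend on $t$.

\emph{The weight.} The quadratic form $p$ given by the coefficients of $\DD$ factors as
\[
p=-(\xi_0+\omega_+)(\xi_0+\omega_-)
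\]
where $\omega_\pm(\tau,x,\xi)$ are homogeneous of degree one and
$\omega_+-\omega_-$ is comparable to $|\xi|$. Near $\Om$, the rays are the trajectories of the
time-dependent Hamiltonians $\omega_\pm$.
By Lemma \ref{lem:ray} and continuity, there is a smooth $\chi:\Tor\to[0,1]$, equal to $1$ on $\B$,
such that all trajectories that end over its support at time $t$ satisfy
$|\xi(t)|\le2C_0e^{-\nu t}|\xi(0)|$.

Let $a_\pm(\tau,x,\xi)$ be constant along the trajectories of $\omega_\pm$ and equal to
$\chi|\xi|^k$ at $\tau=t$. These are homogeneous of degree $k$, and
\begin{equation}\label{eq:small}
|a_\pm|\le M|\xi|^k\quad\text{at }\tau=0\qquad\qquad M=(2C_0e^{-\nu t})^k
\end{equation}
Let $a=a_0+a_1\xi_0$ be the affine function of $\xi_0$ that equals $a_\pm$ at $\xi_0=-\omega_\pm$.
The Poisson bracket $\{p,a\}$ is a polynomial of degree at most two in $\xi_0$, and it vanishes at both roots of $p$.
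So it is $p$ times a symbol of degree $k-1$ that does not depend on $\xi_0$.

Let $\Aa=\Aa_0+\Aa_1D_\tau$, with $D_\tau=-i\p_\tau$, where $\Aa_0\in\Psi^k$ and $\Aa_1\in\Psi^{k-1}$ are
scalar with principal symbols $a_0,a_1$. We may take $\Aa_0=\chi(1-\Delta)^{k/2}$ and $\Aa_1=0$ at $\tau=t$.

Write $\mathcal O^m$ for the operators $R_0+R_1\p_\tau+R_2\p_\tau^2$ with $R_l\in\Psi^{m-l}$ smooth in $\tau$.
Using \eqref{eq:P} for $\p_\tau^2w$, we get
$\|\mathcal O^mw\|_{L^2}\le C\tn W_m$ for $m=j-1,j$. The property of $\{p,a\}$ gives
\[
[\DD,\Aa]\in R\,\DD+\mathcal O^k\qquad\text{for some }R\in\Psi^{k-1}
\]

\emph{The equation for $v=\Aa w$.} We have
$(\DD+\eta^{\alpha i}\p_\alpha\p_i-B^\alpha\p_\alpha)v=\mathcal E$, where
\begin{align*}
\mathcal E={}&\big([\Aa,B^\alpha\p_\alpha]+\Aa B\big)w+[\DD,\Aa]w+\Aa(\zeta^\alpha\p_\alpha w+\zeta w)\\
&+\eta^{\alpha i}[\p_\alpha\p_i,\Aa]w+[\eta^{\alpha i},\Aa]\p_\alpha\p_iw
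\end{align*}
We claim that
\begin{equation}\label{eq:err}
\|\mathcal E\|_{L^2}\le C\big(\tn W_{j-1}+\delta\tn W_j\big)
\end{equation}
The first term is in $\mathcal O^kw$, because $\Aa$ is scalar.
For the second, \eqref{eq:P} bounds $\|\DD w\|_{H^{k-1}}$ by the right side of \eqref{eq:err}.
For the third, use that $H^k$ and $H^{k-1}$ are algebras.
For the fourth, use $[\p_\alpha\p_i,\Aa]\in\mathcal O^{j}$.
For the fifth, set $z=\p_\alpha\p_iw$ and write
\[
[\eta,\Aa]z=[\eta,\Aa_0]z+[\eta,\Aa_1]D_\tau z-\Aa_1\big((D_\tau\eta)z\big)
\]
Here $z$ in $H^{k-1}$ and $D_\tau z$ in $H^{k-2}\subseteq L^\infty$ are bounded by $C\tn W_j$.
So \eqref{eq:kp} applies, and \eqref{eq:err} follows.

Set $V=(v,\p_\tau v)$. The basic energy inequality gives
\begin{equation}\label{eq:en}
\tn{V(t)}_1\le C_1e^{ct}\Big(\tn{V(0)}_1+\int_0^t\|\mathcal E\|_{L^2}\,d\tau\Big)
\end{equation}
The constants $C_1$ and $c$ depend only on $\DD$ and $B^\alpha$, once $\eta$ is small in $C^1$.
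In particular they do not depend on $j$ or $t$.

\emph{The two ends.} At $\tau=0$, eliminate $\p_\tau^2w$ from $\p_\tau v$ using \eqref{eq:P}.
Up to errors bounded as in \eqref{eq:err}, $V(0)$ is a matrix of pseudodifferential operators
applied to $W(0)$. Its principal symbols are linear combinations of $a_+$ and $a_-$, with
homogeneous coefficients that depend only on $\DD$. So \eqref{eq:small} and \eqref{eq:gar} give
\begin{equation}\label{eq:init}
\tn{V(0)}_1\le C_jM\tn{W(0)}_j+C\big(\tn{W(0)}_{j-1}+\delta\tn{W(0)}_j\big)
\end{equation}
At $\tau=t$, $V$ equals $(1-\Delta)^{k/2}(\chi W)$ up to lower order terms. Hence
\[
\|W(t)\|_j\le C_j\tn{V(t)}_1+C\tn{W(t)}_{j-1}
\]
Combine this with \eqref{eq:err}, \eqref{eq:en}, \eqref{eq:init} and Lemma \ref{lem:std}(a).
Finally choose $\delta$ so small that the terms containing it are absorbed by the first term of the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
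Choose $j_0>\frac n2+3$ with $\nu(j_0-1)\ge c+1$. For $j\ge j_0$, Lemma \ref{lem:hf} gives
\[
\|L^mU\|_j\le C_je^{-2\pi m}\|U\|_j+C_{j,m}\|U\|_{j-1}
\]
The inclusion $X_j\subseteq X_{j-1}$ is compact. Hennion's theorem \cite{He} says that
such inequalities bound the essential spectral radius by the exponential rate of the first
coefficient. So the spectrum of the complexification of $L$ in $|z|>e^{-2\pi}$ consists of isolated eigenvalues of finite
algebraic multiplicity.

The resolvent is meromorphic on this connected region, and for large $z$ it is given by the Neumann series.
By analytic continuation, it is compatible with the inclusions between the $X_j$,
and it preserves the closed invariant subspaces $Y_j$. The same then holds for each Riesz projection.
Such a projection has finite rank and $X_{j+1}$ is dense in $X_j$, so its image does not depend on $j$ and
consists of smooth data. Let $\PP$ be the sum of the Riesz projections for $|z|\ge1$. Let
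$\lambda<1$ exceed $e^{-2\pi}$ and the moduli of all other eigenvalues.
\end{proof}

\begin{lemma}\label{lem:con}
The operator $\mathbf c'$ has a right inverse $R$, bounded from $H^{j-1}\times H^{j-2}$ to $X_j$
for all $j\ge j_0$. The same holds for the linearized Einstein constraints on geometric data.
In particular $\mathcal C$ and $\mathcal D_j$ are smooth Hilbert manifolds near the background.
\end{lemma}

\begin{proof}
Let $\bar g,K$ be the first and second fundamental forms. For a function $b$ and a vector field $Z$ on $\B$,
take the variation that fixes the matter data and has
\[
\delta\bar g=b\,\bar g\qquad\qquad
\delta K-(\mathrm{tr}\,\delta K)\bar g=\mathcal L_Z\bar g-(\mathrm{div}Z)\bar g
\]
The linearized constraints become a second order operator in $(b,Z)$ with
principal part $(-(n-1)\Delta b,\,\Delta Z)$. Extend it to $\Tor$, keeping this form.

The kernel of its adjoint is finite-dimensional. By unique continuation \cite{Ar}, no nonzero element of it
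vanishes on $\Tor\setminus\B$. So the image has a finite-dimensional complement that consists of smooth functions
supported outside $\B$. To invert, extend the right hand side to $\Tor$, subtract its component in this complement,
apply the Green's operator, and restrict to $\B$.

A datum $U$ is equivalent to geometric data together with lapse, shift, and $\p_\tau g'_{0\mu}$.
The Einstein constraints involve only the geometric data. Adding
$\delta^0_\mu b_\nu+b_\mu\delta^0_\nu$ to $\p_\tau g'_{\mu\nu}$ adds $g'^{00}b_\mu$ to $\Upsilon_\mu$.
So $\Upsilon$ can be prescribed afterwards. The last claim is the implicit function theorem.
\end{proof}

Fix $s\ge j_0+2$. The projection $\Pi=1-R\mathbf c'$ restricts to a chart $\mathcal C\to Y_s$ near $0$.
Let $F$ be the solution map of \eqref{eq:R} from $\tau=0$ to $\tau=2\pi m$. It preserves $\mathcal C$.
Let $G=\Pi F\,(\Pi|_{\mathcal C})^{-1}$ be its expression in this chart.

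\begin{lemma}\label{lem:three}
There is a constant $C_s$ such that the following holds for every $m\ge1$, with $\theta=C_s\lambda^m$.
If $\delta$ is sufficiently small and $y,y'\in Y_s$ have norm at most $\delta$, then
\begin{align*}
\|G(y)\|_s&\le\theta\|y\|_s+C\|y\|_{s-1}\\
\|G(y)-G(y')\|_{s-1}&\le\theta\|y-y'\|_{s-1}+C\|y-y'\|_{s-2}\\
\|G(y)-G(y')-L^m(y-y')\|_{s-2}&\le C\delta\|y-y'\|_{s-1}
\end{align*}
\end{lemma}

\begin{proof}
For $F$ in place of $G$, combine Lemmas \ref{lem:std} and \ref{lem:hf}, using $e^{-2\pi}<\lambda$.
The map $\mathbf c$ is smooth on $X_j$ for $j=s-2,s-1,s$. So points $U,U'\in\mathcal C$ of norm $O(\delta)$ in $X_s$ satisfy
\[
\|(1-\Pi)(U-U')\|_j\le C\delta\|U-U'\|_j
\]
Hence passing to the chart only adds terms that are absorbed when $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Split $y=a+b$ with $b=\PP y$, and write $|b|=\|b\|_{s-2}$. All norms on $E$ are equivalent.
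Enlarge $C_s$ so that $\|L^ma\|_{s-2}\le\theta\|a\|_{s-2}$.
The norm of $L^{-m}$ on $E$ is bounded by some $\Lambda\ge1$ that grows at most polynomially in $m$.
Fix $m$ so that $\vartheta=6\theta$ satisfies $\vartheta\Lambda\le\frac12$, and set $M=L^m$.

Write $G(y)=a^++b^+$, and let $\Delta$ denote the difference between the values for $y$ and for $y'$.
For small $\delta$, Lemma \ref{lem:three} gives
\begin{align*}
\|\Delta a^+-M\Delta a\|_{s-2}+|\Delta b^+-M\Delta b|&\le C\delta\big(\|\Delta a\|_{s-1}+|\Delta b|\big)\\
\|\Delta a^+\|_{s-1}&\le2\theta\|\Delta a\|_{s-1}+C\big(\|\Delta a\|_{s-2}+|\Delta b|\big)\\
\|a^+\|_s&\le2\theta\|a\|_s+C\big(\|a\|_{s-1}+|b|\big)
\end{align*}
Set $|a|_1=\|a\|_{s-2}+\eps\|a\|_{s-1}$ and $|a|_2=|a|_1+\eps^2\|a\|_s$.
Fix $\eps$ with $C\eps\le\theta/4$, and then take $C\delta\le\theta\eps/4$. We obtain, with a new constant $C$,
\begin{equation}\label{eq:cone}
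\begin{aligned}
|a^+|_2&\le\vartheta\max(|a|_2,|b|)\\
|\Delta a^+|_1&\le\vartheta\max(|\Delta a|_1,|\Delta b|)\\
|\Delta b^+-M\Delta b|&\le C\delta\max(|\Delta a|_1,|\Delta b|)
\end{aligned}
\end{equation}

Let $r$ be small, with $\delta$ a fixed multiple of $r$, and let $|a|_2\le r$.
Consider the sequences $\mathbf b=(b_k)_{k\ge0}$ in $E$ with $\|\mathbf b\|=\sup_k\vartheta^{-k}|b_k|\le r$.
Given one, define
\[
a_0=a\qquad\qquad a_{k+1}=(1-\PP)G(a_k+b_k)
\]
By \eqref{eq:cone} and induction,
\[
|a_k|_2\le\vartheta^k\max(|a|_2,\|\mathbf b\|)\qquad\quad
|\Delta a_k|_1\le\vartheta^k\max(|\Delta a|_1,\|\Delta\mathbf b\|)
\]
In particular the recursion never leaves the domain of $G$. Now set
\[
\tilde b_k=-\sum_{l\ge k}M^{k-l-1}\big(\PP G(a_l+b_l)-Mb_l\big)
\]
The last line of \eqref{eq:cone} and $\vartheta\Lambda\le\frac12$ give
$\|\Delta\tilde{\mathbf b}\|\le Cr\max(|\Delta a|_1,\|\Delta\mathbf b\|)$.
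Also $\tilde{\mathbf b}=0$ when $a=0$ and $\mathbf b=0$.
So for small $r$, the map $\mathbf b\mapsto\tilde{\mathbf b}$ is a contraction of the ball of radius $r$.

At its fixed point, $b_{k+1}=\PP G(a_k+b_k)$. Thus $a_k+b_k$ is an orbit of $G$, with
$\|a_k+b_k\|_s\le C\vartheta^k\|a\|_s$.
Set $\mathcal G(a)=b_0$. By uniqueness, $\mathcal G$ does not change when $r$ is decreased, and on $|a|_2\le r$ it
has Lipschitz constant $O(r)$. Therefore
\[
\Phi(U)=\PP\Pi U-\mathcal G\big((1-\PP)\Pi U\big)
\]
has the required properties. Times between multiples of $2\pi m$ are covered by Lemma \ref{lem:std}.
\end{proof}

\section{Finite codimension stability}\label{sec:fds}

\begin{theorem}[Finite codimension stability]\label{thm:main}
Assume (i), (ii), (iii). Then $J<\infty$. For every sufficiently large $s$ there are $\eps_*,C>0$ and
a Lipschitz submanifold
\[
\mathcal W\subseteq\mathcal D_{s+4}
\]
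of codimension $J$, containing $d_0$, with the following property.

For every $d\in\mathcal W$, the development of $d$ contains a spacelike ball whose induced data,
after a constant rescaling of the metric and an isometry of $\mathcal N$,
are the data at $\tau=0$ of a solution $(g',\phi')$ to \eqref{eq:E} on all of $\Om_+$. This solution satisfies
\[
\|U(\tau)\|_s\le Ce^{-\eps_*\tau}\|d-d_0\|_{s+4}
\]
The manifold $\mathcal W$ is tangent at $d_0$ to a closed subspace whose smooth elements are
exactly the geometric data of the solutions in $\mathcal S_0$.
\end{theorem}

Since $u\to0$ in $C^2$, every scalar polynomial invariant of the curvature tensor that is not identically zero for $g$
is unbounded for $g'$. All causal curves of $g'$ in $\Om_+$ have finite length.

\begin{corollary}\label{cor}
The conclusion of Theorem \ref{thm:main} holds for all the solutions in
Examples \ref{ex:kasner}, \ref{ex:bw} and \ref{ex:ga}.
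\end{corollary}

\begin{theorem}[Choptuik's spacetime]\label{thm:chop}
For the solution in Example \ref{ex:chop}, (i) and (ii) hold, and:
\begin{enumerate}[label=(\alph*)]
\item For each $\ell$, the solutions in $\mathcal S$ of angular momentum $\ell$ span a
finite-dimensional subspace of $\mathcal S/\mathcal S_0$.
\item Assumption (iii) holds if and only if there is no null geodesic with
$\sup_{\tau\in\R}|x(\tau)|<1$. In that case Theorem \ref{thm:main} applies.
\end{enumerate}
\end{theorem}

The corollary and Theorem \ref{thm:chop} are proved in Appendix \ref{app}. We now prove Theorem \ref{thm:main}.

Call an element of $\mathcal S$ \emph{gauged} if the linearization of $\Upsilon$ vanishes on it.
Gauged solutions correspond bijectively to their data, the smooth elements of $Y_j$,
and we identify the two. On \eqref{eq:triv}, the linearization of $\Upsilon$ is
\begin{equation}\label{eq:Z}
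\Box_gZ+\Ric_g(Z)
\end{equation}
Let $E_0\subseteq E$ be the image under $\PP$ of the gauged trivial solutions.

\begin{lemma}\label{lem:J}
A gauged solution $e$ lies in $\mathcal S_0$ if and only if $\PP e\in E_0$. Moreover $J=\dim E/E_0$.
\end{lemma}

\begin{proof}
If $\PP e\in E_0$, subtract a gauged trivial solution to achieve $\PP e=0$.
The rest decays by Theorem \ref{thm:spec}.

Conversely, let $e$ be a trivial solution plus a decaying solution $e_1$.
To gauge $e_1$ we must solve an equation for $Z$ with left side \eqref{eq:Z}.
Divided by $|g^{00}|$, this is a periodic system of the form \eqref{eq:L} with a decaying source.
Let $L_1$ and $\PP_1$ be its period map and its projection from Theorem \ref{thm:spec}.
The data $Z_k$ at $\tau=2\pi k$ satisfy $Z_{k+1}=L_1Z_k+S_k$, where $S_k$ decays exponentially in every $X_j$.
The choice
\[
Z_0=-\sum_{k\ge0}L_1^{-k-1}\PP_1S_k
\]
is smooth and makes both $\PP_1Z_k$ and $(1-\PP_1)Z_k$ decay exponentially.
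So $e$ is a trivial solution plus a gauged decaying solution $e_2$, and the trivial part is gauged as well.
Since $L^m\PP e_2$ decays exponentially while $L^{-m}$ grows at most polynomially on $E$, we get $\PP e_2=0$.
Hence $\PP e\in E_0$.

Finally, every element of $\mathcal S$ is gauged up to a trivial solution, by solving for $Z$ with zero Cauchy data.
Every element of $E$ is smooth, so it is a gauged solution. Thus $\PP$ induces an isomorphism from
$\mathcal S/\mathcal S_0$ to $E/E_0$.
\end{proof}

Let $\sigma:\mathcal D_j\to\mathcal C$ complete geometric data by the lapse and shift of the
background, and by the values of $\p_\tau g'_{0\mu}$ that make $\Upsilon=0$.
This map is smooth. Let $\sigma'$ be its derivative at $d_0$.

\begin{lemma}\label{lem:lapse}
If $e$ is a gauged solution with linearized geometric data $\dot d$, then $e-\sigma'\dot d$ is a gauged trivial solution.
\end{lemma}

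\begin{proof}
The difference has zero geometric data, so it is determined by the variation of $g_{0\mu}$ at $\tau=0$.
Let $Z$ annihilate \eqref{eq:Z}, with $Z=0$ at $\tau=0$. The trivial solution
$(\mathcal L_Zg,d\phi(Z))$ is gauged and has zero geometric data.
The choice of $\p_\tau Z$ at $\tau=0$ produces any variation of $g_{0\mu}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:J} gives $J<\infty$. Let $s\ge j_0+2$.
Choose gauged trivial solutions $T_i$, with parameters $(Z_i,c_i,\Xi_i)$ as in \eqref{eq:triv},
such that the $\PP T_i$ are a basis of $E_0$. Extend the $Z_i$ smoothly beyond $\Om_+$.
For small $\beta=(\beta_i)$, let $\psi_\beta$ and $\iota_\beta$ be the time-one flows of
$\sum\beta_iZ_i$ and $\sum\beta_i\Xi_i$.

For $d\in\mathcal D_{s+4}$, solve \eqref{eq:R} on $[0,4\pi]\times\Tor$ with data $\sigma(d)$.
Since (ii) is a strict condition, the domain of dependence of $\{0\}\times\B$ contains a
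fixed neighborhood of $\{2\pi\}\times\B$. There we obtain a solution $(g_d,\phi_d)$ to \eqref{eq:E}.
Form the new solution
\[
\big(e^{\sum\beta_ic_i}\,\psi_\beta^*g_d,\;\;\iota_\beta\circ\phi_d\circ\psi_\beta\big)
\]
Take its data $U$ at $\tau=2\pi$, and reset the $\tau$-derivatives of the $0\mu$-components of the metric so that $\Upsilon=0$.
This does not change the geometric data. By periodicity, the result is an element $\mathcal U(d,\beta)$ of $\mathcal C$.

The map $\mathcal U$ is strictly differentiable at $(d_0,0)$ with values in $X_s$.
Indeed, by Lemma \ref{lem:std}, $d\mapsto(g_d,\phi_d)$ is strictly differentiable with values in
$C([0,4\pi];H^{s+2}\times H^{s+1})$. The equation expresses the higher $\tau$-derivatives, so the same holds in
the spacetime space $H^{s+2}$. Pullback by $\psi_\beta$ is jointly $C^1$ from $H^{s+2}$ to $H^{s+1}$,
and traces of $H^{s+1}$ functions lie in $X_s$. The other operations are smooth.
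The $T_i$ are already gauged, so the resetting does not affect the derivative, which is
$L(\sigma'\dot d+\sum\dot\beta_iT_i)$.

Consequently $\Phi\circ\mathcal U$ is strictly differentiable at $(d_0,0)$, with derivative
\[
(\dot d,\dot\beta)\;\longmapsto\;L\Big(\PP\sigma'\dot d+\sum\dot\beta_i\,\PP T_i\Big)
\]
Recall that $L$ is invertible on $E$. By Lemmas \ref{lem:J} and \ref{lem:lapse}, there are smooth
$\dot d_1,\ldots,\dot d_J$ whose images under $\PP\sigma'$ form a basis of $E/E_0$. Set
\[
N=\{\dot d\in T_{d_0}\mathcal D_{s+4}\mid\PP\sigma'\dot d\in E_0\}
\]
Use $N\oplus\mathrm{span}(\dot d_1,\ldots,\dot d_J)$ as a chart of $\mathcal D_{s+4}$.
The derivative above is an isomorphism in the last $J$ coordinates together with $\beta$.
By the contraction principle, the equation $\Phi(\mathcal U(d,\beta))=0$ determines these as Lipschitz functions
of the component in $N$. The first $J$ of these functions have derivative zero at the origin.
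Let $\mathcal W$ be their graph.

For $d\in\mathcal W$, apply Theorem \ref{thm:stab} to $\mathcal U(d,\beta)$, whose norm is at most $C\|d-d_0\|_{s+4}$.
The spacelike ball is $\psi_\beta(\{2\pi\}\times\B)$.
The description of $N$ follows from Lemmas \ref{lem:J} and \ref{lem:lapse}, since gauging by a vector field
with zero Cauchy data does not change geometric data.
\end{proof}

\section{Remarks}

\begin{remark}[Smooth data]
Suppose the $N$-component of $d\in\mathcal W$ is smooth. In the chart given by Lemma \ref{lem:con},
the constraints are an elliptic system for $(b,Z)$ with smooth coefficients. So $d$ is smooth in the interior of $\B$,
and such data are dense in $\mathcal W$. For them $(g',\phi')$ is smooth. Up to the rescaling and the isometry of $\mathcal N$, it embeds in the
maximal development of any smooth data set that contains the interior of the ball.
\end{remark}

\begin{remark}[What is not determined]
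We do not compute $J$, which depends on low frequencies. Neutral modes that are not trivial,
such as a change of the Kasner exponents, are counted in $J$.
The theorem concerns a neighborhood of the past light cone, and it does not decide whether the singularity
is visible from infinity.
\end{remark}

\begin{remark}[The missing step for Choptuik's spacetime]
By Lemma \ref{lem:ray}, (iii) holds if and only if there is a $t$ such that every ray in $\Om$ has
$|\xi(\tau-t)|>2|\xi(\tau)|$. This is a strict inequality on a compact set, for the flow of \eqref{eq:chop}
over a finite time. If true, it should be accessible to interval arithmetic, using the data and error bounds in \cite{RT}.
The numerical finding \cite{MG} that the nonspherical linear modes decay suggests that it is true.
\end{remark}

\appendix
\section{Spherically symmetric backgrounds}\label{app}

Let $g$ be invariant under $O(n)$ acting on $x$. Write $\rho=|x|$, let $r$ be the area radius, and let $\p_\theta$ be a unit
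tangent vector of the round unit sphere. The angular momentum $x\wedge\xi$ is constant along rays.
A ray is \emph{radial} if it vanishes.

\begin{lemma}\label{lem:css}
Let (i) hold near $\{\rho\le\rho_0\}$, and let $S=\p_\tau$ satisfy $\mathcal L_Sg=-2\kappa g$.
Suppose $S$ is timelike for $\rho<\rho_0$ and null for $\rho=\rho_0$, and that for $\rho\le\rho_0$,
\[
\Ric_g(S,S)<(n-1)\kappa^2\qquad\qquad\Ric_g(\p_\theta,\p_\theta)\le n-2
\]
Then (ii) and (iii) hold on every ball of radius slightly larger than $\rho_0$.
\end{lemma}

\begin{proof}
The function $V=-g(S,S)/r^2$ depends only on $\rho$, and $Sr=-\kappa r$.

\emph{The light cone.} The hypersurface $\rho=\rho_0$ is null with generator $S$, say $\nabla_SS=\varkappa S$.
Raychaudhuri's equation reads $\kappa^2+\varkappa\kappa=-\Ric_g(S,S)/(n-1)$, so $\varkappa+2\kappa>0$.
From $\mathcal L_Sg=-2\kappa g$ we get, on this hypersurface,
\[
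\tfrac12d\big(g(S,S)\big)=-(\varkappa+2\kappa)\,g(S,\cdot)
\]
Hence $V$ has a simple zero at $\rho_0$, and future-directed timelike vectors cross $\rho=\rho_0$ outward.
For slightly larger $\rho$, the vector $S$ is spacelike, and so are the level sets of $\rho$. This gives (ii).

\emph{No photon sphere.} We claim that $V'<0$ on $(0,\rho_0)$. This holds near $0$, where $V\sim\mathrm{const}/\rho^2$.
Suppose $V'$ has a first zero. Near it, write
\[
\tilde g=r^{-2}g=-V\,d\tilde\tau^2+dl^2+g_{S^{n-1}}
\]
with $S=\p_{\tilde\tau}$ and $l$ an increasing function of $\rho$. At the zero we have $V_l=0$ and $V_{ll}\ge0$.
There $X=V^{-1/2}S+\p_\theta$ is the tangent of an affinely parametrized null geodesic of $\tilde g$.
The conformal transformation law of the Ricci tensor gives
\begin{align*}
\Ric_g(X,X)&=\Ric_{\tilde g}(X,X)+(n-1)\,r\,X^2(r^{-1})\\
&=\frac{V_{ll}}{2V}+(n-2)+\frac{(n-1)\kappa^2}{V}
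\end{align*}
By symmetry the left side equals $\Ric_g(S,S)/V+\Ric_g(\p_\theta,\p_\theta)$. This contradicts the hypotheses.

\emph{Radial rays.} Let $y$ be the signed coordinate along a diameter. A ray of the right-moving family satisfies
$\dot y=w(y)$ and $\dot\xi=-w'(y)\xi$. The speed $w$ has exactly one zero, at $y=-\rho_0$, and $w'>0$ there.
So $y\to-\rho_0$ and $|\xi|\to\infty$ in the past. The other family is its mirror image.

\emph{Other rays.} Suppose one has bounded momentum in the past. Then $\rho$ stays away from $0$.
Translate it along a sequence of times tending to $-\infty$ that realizes $\limsup\rho$, and take a limit.
We get a non-radial ray on which $\rho$ attains a maximum. Its projection to the $(\tau,\rho)$ plane is a timelike geodesic of
$\tilde g$, tangent to $S$ at the maximum. So $\rho<\rho_0$ there, and the second derivative of $l$ with respect to
proper time is $-V_l/(2V)>0$. This is a contradiction.
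\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Example \ref{ex:kasner} was checked directly. For the other two we use Lemma \ref{lem:css}.
In Example \ref{ex:bw}, with $t=-e^{-\tau}$ and $\rho=r/|t|$, we have
\[
\kappa=1\qquad\Ric_g(S,S)=0\qquad\Ric_g(\p_\theta,\p_\theta)=2\alpha\sin^2F<1
\]
In Example \ref{ex:ga} we have $\rho_0=1$ and
\[
\kappa=2q\qquad\Ric_g(S,S)=4q^2-2q<\kappa^2\qquad\Ric_g(\p_\theta,\p_\theta)=0\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chop}]
Assumption (i) is the result of \cite{RT}. Let $\xi_\rho$ be the radial component of $\xi$. By \eqref{eq:chop},
\[
\omega_\pm=\mu\rho\,\xi_\rho\pm\sqrt{\mu^2\xi_\rho^2+(\mu+Q\rho^2)^2|x\wedge\xi|^2/\rho^2}
\]
Hence $\dot\rho\ge\mu(\rho-1)$ along all rays, which gives (ii).
The last term of \eqref{eq:chop} vanishes to second order at $x\wedge\xi=0$. So radial rays satisfy
\[
\dot\xi=-\mu\xi\qquad\qquad\dot x=\mu\big(x\pm\xi/|\xi|\big)
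\]
and on them $|\xi|\to\infty$ and $\rho\to1$ as $\tau\to-\infty$.

(b) Suppose a ray has bounded momentum in the past. It is not radial, so the formula for $\omega_\pm$ gives
$\dot\rho\ge\mu(\rho-1+\eps)$ for some $\eps>0$. A limit of its translates by powers of $\T$ is a ray that lies in $\Om$ for all
$\tau\in\R$ and satisfies the same inequality. On it $\rho\le1-\eps$, since otherwise $\rho$ would grow exponentially.

Conversely, suppose (iii) holds and a ray has $\sup\rho<1$. By Lemma \ref{lem:ray}, $|\xi|\to\infty$ in the past, while
$x\wedge\xi$ is constant. Translate by powers of $\T$, normalize $\xi$, and take a limit.
The result is a radial ray with $\sup\rho<1$, which is impossible.

(a) The operator $L$ commutes with rotations. Let $X_j^\ell\subseteq X_j$ be the isotypic subspace of angular momentum $\ell$.
Lie derivatives along rotations are bounded on it. They differ from the operators
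$\Omega_{ab}=x^a\p_b-x^b\p_a$ by constant matrices. So
\begin{equation}\label{eq:rot}
\|\Omega_{ab}U\|_{j-1}\le C\|U\|_{j-1}\qquad\text{for }U\in X_j^\ell
\end{equation}

We claim that Lemma \ref{lem:hf} holds for \eqref{eq:L} on $X_j^\ell$, with $\nu=\mu$.
Its proof used (iii) only for \eqref{eq:small}, and hence only in \eqref{eq:init}.
Choose $\chi$ supported close to $\B$. By (ii), the symbols $a_\pm$ at $\tau=0$ are then supported over the interior of $\B$.
They satisfy \eqref{eq:small}, with $C_0=1$, on the set $x\wedge\xi=0$. Cutting off near this set, write
\[
a_\pm=a_\pm'+\sum_{a<b}c_\pm^{ab}\,(x^a\xi_b-x^b\xi_a)
\]
where $|a'_\pm|\le2M|\xi|^k$, and the $c_\pm^{ab}$ are smooth symbols of degree $k-1$ supported over the interior of $\B$.
The part $a'_\pm$ is estimated as before. By \eqref{eq:rot}, the sum contributes at most $C\|W(0)\|_{j-1}$ to \eqref{eq:init}.
This proves the claim.

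The proof of Theorem \ref{thm:spec} now gives a finite-rank projection on $X_j^\ell$, and every gauged solution in its kernel decays.
Every solution of angular momentum $\ell$ can be gauged within this class, by solving for $Z$ with zero Cauchy data.
Hence these solutions span a finite-dimensional subspace of $\mathcal S/\mathcal S_0$.
\end{proof}

\end{document}
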